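# On the local solvability of invariant differential operators on symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Résumé :** Tout opérateur différentiel invariant non nul sur un espace symétrique quelconque est localement résoluble.

**Abstract:** We prove that every nonzero invariant differential operator on an arbitrary symmetric space is locally solvable. The same holds for every nonzero operator whose coefficients are parallel for a torsion-free connection. The proof rests on a deformation of the coefficients of the Campbell–Hausdorff formula.

## 1 Introduction

### 1.1 The problem of local solvability

Let $G$ be a real Lie group and $H$ a closed subgroup. We call $G/H$ a symmetric space if
$$\mathfrak g=\mathfrak h\oplus\mathfrak p,\qquad \mathrm{Ad}(H)\mathfrak p=\mathfrak p,\qquad[\mathfrak p,\mathfrak p]\subset\mathfrak h .$$
We do not assume that $G$ is semisimple or solvable, nor that $H$ is compact.

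A differential operator $D$ is *locally solvable* if every point has a neighbourhood $U$ in which $Dv=f$ has a distribution solution for every $f\in C_c^\infty(U)$. The problem considered here is the following.

*Is every nonzero $G$-invariant differential operator on a symmetric space locally solvable?*

For a vector space this is the theorem of Malgrange and Ehrenpreis. For general homogeneous spaces it is false, since Lewy's operator [L] is left invariant on the Heisenberg group. The answer is known to be positive in several cases.

- Helgason [He] treated Riemannian symmetric spaces in 1964.
- For a group, viewed as $(G\times G)/G$, the operators are the bi-invariant ones. The nilpotent case is due to Raïs [Ra], the solvable case to Duflo–Raïs [DR] and Rouvière [R1], and the general case to Duflo [D].
- Benoist [B] treated nilpotent symmetric spaces, and Rouvière [R2] solvable ones.
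- On semisimple symmetric spaces, Chang [C] studied the Laplacian. For operators of higher order, van den Ban and Schlichtkrull [BS] proved convexity theorems, which do not by themselves give local solvability.

To our knowledge the general case has remained open, even for semisimple spaces of higher rank with $H$ noncompact.

It is useful to recall where the method of Kashiwara and Vergne [KV] stops. One rescales the bracket, and the Campbell–Hausdorff series then varies by an adjoint vector field:
$$\partial_tZ_t(X,Y)=\big([X,F_t]\cdot\partial_X+[Y,G_t]\cdot\partial_Y\big)Z_t(X,Y).\tag{1}$$
On a product of two invariant distributions, such a field acts through its divergence alone. For groups, the divergence is absorbed by the Jacobian of the exponential map [T], [AM]. An invariant fundamental solution can then be carried from $\mathfrak g$ to $G$.

For a symmetric space there remains a correcting factor, Rouvière's function $e(X,Y)$ [R2], [R3], [CT]. The transfer works when $e=1$, but this already fails for the two-dimensional sphere. In general one would need an $H$-invariant solution of an equation with variable coefficients, and one cannot average over a noncompact $H$.

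### 1.2 Deformation of the coefficients and results

Torossian [T] observed that rescaling the bracket is not the only way to obtain an equation of the form (1). He writes the coefficients of the Campbell–Hausdorff series as integrals and lets these integrals depend on a geometric parameter. Stokes' formula then shows that the derivative is an adjoint vector field. The intermediate series need not be associative.

We use this idea in a simple form, where the parameter is a path in the plane. The derivative is given by Cartan's structure equation. No Lie algebra is involved, so the construction applies to any torsion-free connection.

We also put the resulting equation to a different use. Let $P$ be the symbol of $D$. The derivatives $P^{(\alpha)}$ are not invariant, but they span a finite-dimensional filtered $H$-module. The adjoint vector field acts nilpotently on the tensor square of this module. It follows that the operators attached to the $P^{(\alpha)}$ commute, up to products of such operators with one more derivative in total.

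This is enough for the energy method that Hörmander [Hö] devised for constant coefficients, and that Rouvière [R1] adapted to bi-invariant operators. We need neither an invariant fundamental solution nor the value of $e$.

Consider a connected manifold with a torsion-free connection $\nabla$. An operator *with parallel coefficients* is an operator
$$D=\sum_{k=0}^m P_k^{\,i_1\dots i_k}\nabla_{i_1}\cdots\nabla_{i_k},$$
where the $P_k$ are parallel symmetric tensors with complex values. Section 2.2 extends this definition to line bundles. We can now state our result.

**Theorem:** *Let $D\neq0$ be an operator of order $m$ with parallel coefficients for a torsion-free connection. Every point is the centre of coordinate balls $B_r$ such that, for $r$ small, $D$ has a right inverse on $L^2(B_r)$ of norm $O(r^m)$.*

*In particular, every nonzero invariant differential operator on a symmetric space $G/H$, acting on functions or between homogeneous line bundles, is locally solvable. In that case every point has a neighbourhood $U$ with the following property. For each distribution $f$ on $G/H$, the equation $Dv=f$ has a distribution solution in $U$, and it has a smooth solution in $U$ if $f$ is smooth.*

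Taking for $f$ a Dirac mass gives a local fundamental solution.

## 2 Recollections on torsion-free connections

### 2.1 Frames and geodesic flows

Let $H$ be a Lie group acting linearly on a real vector space $\mathfrak p$ of dimension $n$. Let $\mathcal F\to M$ be a principal $H$-bundle over an $n$-manifold, with a connection form $\omega$. Let $\theta$ be an equivariant $\mathfrak p$-valued $1$-form on $\mathcal F$ whose kernel is the vertical tangent space.

We assume that the torsion vanishes. The structure equations then read
$$d\theta+\omega\wedge\theta=0,\qquad d\omega+\tfrac12[\omega,\omega]=\Omega,\tag{2}$$
where the curvature $\Omega$ is a horizontal $2$-form with values in $\mathfrak h$.

For $u\in\mathcal F$ and small $X\in\mathfrak p$, we write $ue^X$ for the image of $u$ under the time-one flow of the vector field on which $\theta=X$ and $\omega=0$. By equivariance,
$$(uh)e^X=(ue^{hX})h\qquad(h\in H).\tag{3}$$

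### 2.2 Operator attached to a polynomial

Fix a basis $e_1,\dots,e_n$ of $\mathfrak p$. An element $Q$ of $S=\mathbb C[e_1,\dots,e_n]$ defines a constant coefficient operator $Q(\partial_X)$ on $\mathfrak p$. The group $H$ acts on $S$, and
$$Q(\partial_X)\,\Phi(hX)\big|_0=(h\cdot Q)(\partial_X)\,\Phi(X)\big|_0 .$$

Let $\chi$ be a character of $H$. Sections of the associated line bundle $L_\chi$ are functions $f$ on $\mathcal F$ with $f(uh)=\chi(h)^{-1}f(u)$. Put
$$D_Qf(u)=Q(\partial_X)f(ue^X)\big|_0 .$$
By (3),
$$D_Qf(uh)=\chi(h)^{-1}D_{h\cdot Q}f(u).\tag{4}$$

Suppose that $P\in S$ satisfies $h\cdot P=\lambda(h)P$ for a character $\lambda$. Then $D_P$ maps sections of $L_\chi$ to sections of $L_{\chi\lambda^{-1}}$. These are the operators with parallel coefficients.

To recover the definition of the introduction, take for $\mathcal F$ the set of linear frames in which the tensors $P_k$ have the same components as in one chosen frame. Take for $H$ the stabilizer of these components, and $\chi=\lambda=1$.

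### 2.3 Symmetric spaces

For a symmetric space take $\mathcal F=G$. Let $\omega$ and $\theta$ be the components in $\mathfrak h$ and $\mathfrak p$ of the Maurer–Cartan form. The first equation in (2) holds because $[\mathfrak p,\mathfrak p]\subset\mathfrak h$, and $ue^X=u\exp X$.

Every invariant operator $D:L_\chi\to L_{\chi'}$ has parallel coefficients. Indeed $Df(1)=P(\partial_X)f(\exp X)|_0$ for a unique $P\in S$, and $D=D_P$ by invariance. Equation (4) then gives $h\cdot P=\chi(h)\chi'(h)^{-1}P$.

### 2.4 Derivatives of the symbol

From now on $D=D_P$, where $P\neq0$ has degree $m$ and spans an $H$-stable line. For $Q\in S$, let $Q^{(\alpha)}$ denote its partial derivatives, and put $Q^*(e)=\overline Q(-e)$. Define
$$\Sigma_k=\{P^{(\alpha)},\,(P^*)^{(\alpha)}:|\alpha|=k\},\qquad \mathcal W_k=\mathrm{span}\bigcup_{j\geq k}\Sigma_j .$$

The spaces $\mathcal W_k$ are finite dimensional and decreasing, with $\mathcal W_m=\mathbb C$ and $\mathcal W_{m+1}=0$. Each is stable under $Q\mapsto Q^*$. Each is also stable under $H$, because the lines $\mathbb CP$ and $\mathbb CP^*$ are. If $Q\in\mathcal W_k$, then $Q^{(\alpha)}\in\mathcal W_{k+|\alpha|}$.

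We shall use Leibniz' rule in the form
$$Q(\partial_X)\,\Phi(X,X)\big|_0=\sum_\alpha\frac1{\alpha!}\,\partial_{X'}^\alpha\, Q^{(\alpha)}(\partial_X)\,\Phi(X',X)\big|_{X=X'=0}.\tag{5}$$

## 3 Deforming the Campbell–Hausdorff formula

### 3.1 The formula in terms of paths

Choose smooth functions $\rho_1,\rho_2$ of integral $1$, supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. For $s\in[0,1]$ put
$$a_s=(1-s)\rho_1+s\rho_2,\qquad b_s=s\rho_1+(1-s)\rho_2 .$$
Both have integral $1$. Thus $(a_s,b_s)$ is the velocity of a plane path from $(0,0)$ to $(1,1)$.

For $u\in\mathcal F$ and small $X,Y\in\mathfrak p$, let $\gamma:[0,1]\to\mathcal F$ be the solution of
$$\gamma(0)=u,\qquad\omega(\gamma'(\tau))=0,\qquad\theta(\gamma'(\tau))=a_s(\tau)X+b_s(\tau)Y .$$
Write $\Psi_s(u;X,Y)=\gamma(1)$. This is smooth in all its arguments, and
$$\Psi_0=ue^Xe^Y,\qquad\Psi_{1/2}=ue^{X+Y},\qquad\Psi_1=ue^Ye^X .$$

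### 3.2 Computing the derivative

Fix $u$, and let $\delta$ be a tangent vector to the space of parameters $(s,X,Y)$. Put
$$V(\tau)=\theta(\delta\gamma(\tau))\in\mathfrak p,\qquad W(\tau)=\omega(\delta\gamma(\tau))\in\mathfrak h .$$
Both vanish at $\tau=0$. Evaluating (2) on $(\gamma',\delta\gamma)$ gives
$$V'=\delta(a_sX+b_sY)+W\cdot(a_sX+b_sY),\qquad W'=\Omega(\gamma',\delta\gamma).\tag{6}$$

Integrate the first equation. Since $\int a_s=\int b_s=1$ for all $s$, we get
$$V(1)=\delta X+\delta Y+I_1(\delta)\,X+I_2(\delta)\,Y,\tag{7}$$
where
$$I(\delta)=(I_1(\delta),I_2(\delta))=\Big(\int_0^1a_sW\,d\tau,\ \int_0^1b_sW\,d\tau\Big)\in\mathfrak h\oplus\mathfrak h .$$

At $X=Y=0$ we have $\gamma'=0$. The second equation in (6) then gives $W\equiv0$, so $I(\delta)=0$ there for every $\delta$. We obtain our first theorem.

**Theorem 1.** *There are smooth $\mathfrak h$-valued functions $F_0,F_1,F_2$ of $(s,u,X,Y)$, defined near $X=Y=0$ and vanishing at $X=Y=0$, such that every local section $f$ of $L_\chi$ satisfies*
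$$\partial_s\,f(\Psi_s)=\Big((F_1X)\cdot\partial_X+(F_2Y)\cdot\partial_Y-d\chi(F_0)\Big)f(\Psi_s).\tag{8}$$

*Proof:* For $A,B\in\mathfrak h$, put $\delta_{A,B}=(AX)\cdot\partial_X+(BY)\cdot\partial_Y$ and $L(A,B)=I(\delta_{A,B})$. The endomorphism $L$ of $\mathfrak h\oplus\mathfrak h$ depends smoothly on $(s,u,X,Y)$ and vanishes at $X=Y=0$. For small $X,Y$ we may therefore define
$$(F_1,F_2)=(1+L)^{-1}I(\partial_s).$$

Take $\delta=\partial_s-\delta_{F_1,F_2}$. Then $\delta X=-F_1X$ and $\delta Y=-F_2Y$, while
$$I(\delta)=I(\partial_s)-L(F_1,F_2)=(F_1,F_2).$$
By (7), $V(1)=0$. Hence $\delta\Psi_s$ is the vertical vector generated by $F_0:=W(1)$, and $\delta f(\Psi_s)=-d\chi(F_0)f(\Psi_s)$. This is (8). The three functions vanish at $X=Y=0$ because $W$ does. $\Box$

### 3.3 Comments

On a symmetric space, $\Psi_s=u\exp Z_s(X,Y)$ for a Lie series
$$Z_s(X,Y)=X+Y+(\tfrac12-s)[X,Y]+\cdots$$
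whose coefficients are iterated integrals of $a_s$ and $b_s$. As in [T], the bracket is fixed and only the coefficients move. For symmetric spaces, Rouvière [R2] had obtained an equation of the same shape by rescaling the bracket.

We shall use only the shape of (8) and the vanishing of the $F_i$ at the origin. No trace identity is required.

Torsion would add to (7) a term which need not lie in $\mathfrak hX+\mathfrak hY$. The main theorem then fails. Lewy's operator has parallel coefficients for the connection on the Heisenberg group in which left invariant fields are parallel.

## 4 The derived operators

### 4.1 Expression in coordinates

Fix a point of $M$, a coordinate neighbourhood $O$ centred at it, and a section $\sigma:O\to\mathcal F$. For small $X$ write
$$\sigma(x)e^X=\sigma(z(x,X))\,h(x,X),\qquad z(x,0)=x,\quad h(x,0)=1 .$$
After a linear change of coordinates, $\partial_Xz(0,0)$ is the identity matrix.

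We identify a section $f$ of $L_\chi$ with the function $\varphi=f\circ\sigma$. Every $Q\in S$, invariant or not, then gives a scalar differential operator on $O$:
$$A_Q\varphi(x)=D_Qf(\sigma(x))=Q(\partial_X)\Big[\chi(h(x,X))^{-1}\varphi(z(x,X))\Big]_0 .\tag{9}$$
In this trivialization $D=A_P$, and $A_1$ is the identity. Adjoints are taken with respect to Lebesgue measure $dx$.

Let $\mathcal A_k$ be the space of finite sums of operators $cA_Q$, with $c\in C^\infty(O)$ and $Q\in\mathcal W_k$. Let
$$\mathcal B_k=\sum_{i+j=k}\mathcal A_i\mathcal A_j .$$
Both families are decreasing.

**Proposition 1.** *Let $Q\in\mathcal W_k$ and $c\in C^\infty(O)$. Then*
$$A_Q(c\varphi)=cA_Q\varphi+\sum_{\alpha\neq0}c_\alpha A_{Q^{(\alpha)}}\varphi,\qquad c_\alpha(x)=\frac1{\alpha!}\,\partial_X^\alpha c(z(x,X))\big|_0,\tag{10}$$
*and*
$$A_Q^*-A_{Q^*}\in\mathcal A_{k+1}.\tag{11}$$
*In particular, $\mathcal A_k$ is stable under taking adjoints.*

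*Proof:* Formula (10) follows from (5) and (9).

For (11), let $\varphi,\psi\in C_c^\infty(O)$, and let $f$ be the section corresponding to $\psi$. We have
$$\langle A_Q\varphi,\psi\rangle=Q(\partial_X)\int\chi(h(x,X))^{-1}\varphi(z(x,X))\,\overline{\psi(x)}\,dx\;\Big|_0 .$$

For small $X$ make the change of variable $y=z(x,X)$, and put $\kappa(y,X)=h(x,X)$. By (3),
$$\sigma(x)=(\sigma(y)\kappa)e^{-X}=(\sigma(y)e^{-\kappa X})\kappa ,$$
so that $\psi(x)=\chi(\kappa)^{-1}f(\sigma(y)e^{-\kappa X})$. Collect the Jacobian and the characters into one smooth function $J$, with $J(y,0)=1$. Then
$$A_Q^*\psi(y)=\overline Q(\partial_X)\Big[J(y,X)\,f\big(\sigma(y)e^{-\kappa(y,X)X}\big)\Big]_0 .$$

Apply (5), with $X'$ standing for the argument of $J$ and $\kappa$. This gives
$$A_Q^*\psi(y)=\sum_\alpha\frac1{\alpha!}\,\partial_{X'}^\alpha\Big[J(y,X')\,D_{(\kappa(y,X')\cdot Q^{(\alpha)})^*}f(\sigma(y))\Big]_{X'=0}.$$
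The term $\alpha=0$ is $A_{Q^*}\psi(y)$. In the other terms, $(\kappa\cdot Q^{(\alpha)})^*$ is a smooth function of $(y,X')$ with values in $\mathcal W_{k+1}$. Expanding it in a basis of $\mathcal W_{k+1}$ proves (11).

The last assertion follows from (10), (11) and $(cA_Q)^*=A_Q^*\,\overline c$. $\Box$

### 4.2 Commutators

The next proposition is where the deformation is used.

**Proposition 2.** *If $Q\in\mathcal W_i$ and $R\in\mathcal W_j$, then $A_QA_R-A_RA_Q\in\mathcal B_{i+j+1}$.*

*Proof:* Put $\mathcal V_k=\sum_{i+j=k}\mathcal W_i\otimes\mathcal W_j$. This is a decreasing filtration of the finite-dimensional space $\mathcal V_0$, and $\mathcal V_k=0$ for $k>2m$. For a function $\Phi(X,Y)$ write
$$(Q\otimes R\mid\Phi)=Q(\partial_X)R(\partial_Y)\Phi(0,0).$$
For a smooth map $T:O\to\mathcal V_0$, define an operator $\Pi_s(T)$ by
$$\Pi_s(T)\varphi(x)=\big(T(x)\mid f(\Psi_s(\sigma(x);\cdot,\cdot))\big),\qquad\varphi=f\circ\sigma .$$

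*Step 1: comparison of $A_QA_R$ with $\Pi_0$.* Since $\sigma(z)=\sigma(x)e^Xh^{-1}$, equation (4) gives
$$\chi(h)^{-1}(A_R\varphi)(z)=D_{h^{-1}\cdot R}f(\sigma(x)e^X).$$
Therefore
$$A_QA_R\varphi(x)=Q(\partial_X)\Big[\big(h(x,X)^{-1}\cdot R\big)(\partial_Y)\,f(\sigma(x)e^Xe^Y)\Big]_{X=Y=0}.$$

The function $h(x,X)^{-1}\cdot R$ takes its values in $\mathcal W_j$ and equals $R$ at $X=0$. By (5),
$$A_QA_R=\Pi_0(Q\otimes R)+\Pi_0(T'),$$
where $T'$ takes its values in $\mathcal V_{i+j+1}$.

This holds for all $i,j,Q,R$, and $\Pi_0$ is $C^\infty(O)$-linear. By descending induction on $k$, we get $\Pi_0(T)\in\mathcal B_k$ whenever $T$ takes its values in $\mathcal V_k$. Hence
$$A_QA_R\equiv\Pi_0(Q\otimes R)\pmod{\mathcal B_{i+j+1}}.\tag{12}$$

*Step 2: comparison of $\Pi_0$ with $\Pi_1$.* We transpose the right side of (8) under the pairing $(\cdot\mid\cdot)$. Two kinds of operator occur.

- For $A\in\mathfrak h$, the transpose of $(AX)\cdot\partial_X$ is $Q\otimes R\mapsto (A\cdot Q)\otimes R$. It preserves each $\mathcal V_k$, and so does the transpose of $(AY)\cdot\partial_Y$.
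- The transpose of multiplication by $c(X,Y)$ is
$$Q\otimes R\longmapsto\sum_{\alpha,\beta}\frac{\partial_X^\alpha\partial_Y^\beta c(0,0)}{\alpha!\,\beta!}\;Q^{(\alpha)}\otimes R^{(\beta)} .$$
If $c(0,0)=0$, it maps $\mathcal V_k$ into $\mathcal V_{k+1}$.

Expand $F_0,F_1,F_2$ in a basis of $\mathfrak h$. Their components vanish at $X=Y=0$. By Theorem 1 there are thus endomorphisms $K_s(x)$ of $\mathcal V_0$, smooth in $(s,x)$, such that
$$\partial_s\Pi_s(T)=\Pi_s(K_sT),\qquad K_s(x)\,\mathcal V_k\subset\mathcal V_{k+1}.$$

Solve the linear differential equation $\partial_sT_s=-K_sT_s$ with $T_1=Q\otimes R$. The solution is smooth in $x$, and $T_s-Q\otimes R$ takes its values in $\mathcal V_{i+j+1}$. Moreover $\Pi_s(T_s)$ does not depend on $s$. So
$$\Pi_1(Q\otimes R)=\Pi_0(T_0)\equiv\Pi_0(Q\otimes R)\pmod{\mathcal B_{i+j+1}}.$$

Finally $\Psi_1=ue^Ye^X$, so $\Pi_1(Q\otimes R)=\Pi_0(R\otimes Q)$. Applying (12) to $(Q,R)$ and to $(R,Q)$ completes the proof. $\Box$

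## 5 The a priori inequality

### 5.1 Estimates on a small ball

Let $B_r=\{|x|<r\}$. We take $r\leq r_1\leq1$, where $\overline{B_{r_1}}\subset O$. All norms are $L^2$ norms. The letter $C$ denotes constants independent of $r$ and of the test functions. For $\varphi\in C_c^\infty(B_r)$ put
$$N_k(\varphi)=r^{-k}\max_{Q\in\Sigma_k}\|A_Q\varphi\|,\qquad N(\varphi)=\max_{0\leq k\leq m}N_k(\varphi).$$

By definition of $\mathcal A_k$, every fixed $A\in\mathcal A_k$ satisfies
$$\|A\varphi\|\leq Cr^kN(\varphi).\tag{13}$$
In particular $\|\varphi\|\leq Cr^mN(\varphi)$. Since $\mathcal A_i$ is stable under adjoints, every fixed $B\in\mathcal B_k$ satisfies
$$|\langle B\varphi,\psi\rangle|\leq Cr^kN(\varphi)N(\psi)\qquad(\varphi,\psi\in C_c^\infty(B_r)).$$

Let $Q\in\mathcal W_i$ and $R\in\mathcal W_j$. By (11) and Proposition 2,
$$A_R^*A_Q\equiv A_{R^*}A_Q\equiv A_QA_{R^*}\equiv A_{Q^*}^*A_{R^*}\pmod{\mathcal B_{i+j+1}}.$$
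Consequently
$$\big|\langle A_Q\varphi,A_R\psi\rangle-\langle A_{R^*}\varphi,A_{Q^*}\psi\rangle\big|\leq Cr^{i+j+1}N(\varphi)N(\psi).\tag{14}$$

Next apply (10) to a coordinate function $c=x_l$. Recall that $\partial_Xz(0,0)$ is the identity. For $|\alpha|=1$ we thus have $c_\alpha=1+O(r)$ on $B_r$ if $\alpha$ is the $l$-th unit multi-index, and $c_\alpha=O(r)$ otherwise. For $|\alpha|\geq2$ the $c_\alpha$ are bounded. Hence, for $Q\in\mathcal W_k$,
$$A_Q(x_l\varphi)=x_lA_Q\varphi+A_{\partial_lQ}\varphi+E,\qquad\|E\|\leq Cr^{k+2}N(\varphi),\tag{15}$$
where $\partial_lQ=\partial Q/\partial e_l$. Each term on the right has norm at most $Cr^{k+1}N(\varphi)$, so
$$N(x_l\varphi)\leq CrN(\varphi).\tag{16}$$

We can now show that $D$ and $D^*$ dominate all the derived operators.

**Theorem 2.** *There are $r_0>0$ and $C$ such that, for $r\leq r_0$ and $\varphi\in C_c^\infty(B_r)$,*
$$N(\varphi)\leq C\|D\varphi\|\qquad\text{and}\qquad N(\varphi)\leq C\|D^*\varphi\| .$$

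*Proof:* Assume $\varphi\neq0$, and write $N_k$ and $N$ for $N_k(\varphi)$ and $N(\varphi)$. Then $N>0$.

Equation (14) with $Q=R=P$ gives $\big|\,\|A_P\varphi\|^2-\|A_{P^*}\varphi\|^2\big|\leq CrN^2$. Put $\mu=\min(\|A_P\varphi\|,\|A_{P^*}\varphi\|)$. We obtain
$$N_0^2\leq\mu^2+CrN^2.\tag{17}$$

Let $k<m$ and $R\in\Sigma_{k+1}$. Write $R=\partial_lQ$ with $Q\in\Sigma_k$. By (15),
$$\|A_R\varphi\|^2=\langle A_Q(x_l\varphi),A_R\varphi\rangle-\langle x_lA_Q\varphi,A_R\varphi\rangle-\langle E,A_R\varphi\rangle .$$
The second term is bounded by $r^{2k+2}N_kN$, and the third by $Cr^{2k+3}N^2$.

By (14) and (16), the first term differs by at most $Cr^{2k+3}N^2$ from
$$\langle A_{R^*}(x_l\varphi),A_{Q^*}\varphi\rangle .$$
Here $\|A_{R^*}(x_l\varphi)\|\leq Cr^{k+2}N$ by (13) and (16). Also $\|A_{Q^*}\varphi\|\leq r^kN_k$, because $Q^*\in\pm\Sigma_k$.

Adding these bounds, dividing by $r^{2k+2}$ and taking the maximum over $R$, we find
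$$N_{k+1}^2\leq C\,(N_k+rN)\,N.\tag{18}$$

Put $\varepsilon=\max(\mu/N,\sqrt r\,)$, so that $0<\varepsilon\leq1$. By (17), $N_0/N\leq C\varepsilon$. By (18) and induction,
$$N_k/N\leq C\varepsilon^{2^{-k}}\qquad(0\leq k\leq m).$$
One of these ratios equals $1$. Hence $\varepsilon\geq c$ for a constant $c>0$ independent of $r$ and $\varphi$. If $r<c^2$, this forces $\mu\geq cN$.

The first inequality follows, since $D=A_P$. For the second, $D^*-A_{P^*}\in\mathcal A_1$ by (11). So $\|D^*\varphi\|\geq(c-Cr)N$ by (13), and it suffices to take $r_0$ small. $\Box$

### 5.2 Comments and examples

The last step of the proof applies equally to $D+A$ for any $A\in\mathcal A_1$. One may therefore add to $D$ any combination of the $A_{P^{(\alpha)}}$, $\alpha\neq0$, with arbitrary smooth coefficients.

No condition is placed on the characteristics. On $SL(n,\mathbb R)/SO(p,q)$ with $pq\neq0$, for instance, take a homogeneous invariant symbol without a term linear in the basic invariants. Its differential vanishes on the whole real nilpotent cone. The theory of operators of principal type does not apply directly to it, whereas Theorem 2 does.

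The result cannot be made global without further hypotheses, as the Laplacian of a compact symmetric space shows. Nor do we claim that the local fundamental solution can be chosen $H$-invariant.

### 5.3 Conclusion and proof of the main theorem

Let $r\leq r_0$ and $B=B_r$. By (13) and Theorem 2,
$$\|\varphi\|\leq Cr^m\|D^*\varphi\|\qquad(\varphi\in C_c^\infty(B)).$$
The map $D^*\varphi\mapsto\varphi$ is therefore well defined and bounded. Extend it by continuity, and by zero on the orthogonal complement of its domain in $L^2(B)$. Let $\mathcal E$ be the adjoint of this extension.

Then $\|\mathcal E\|\leq Cr^m$, and $\langle\mathcal Ef,D^*\varphi\rangle=\langle f,\varphi\rangle$ for all test functions $\varphi$. Thus $D\mathcal Ef=f$ in $B$ for every $f\in L^2(B)$. This proves the first assertion. By Section 2.3, it also proves local solvability on every symmetric space.

Now let $M=G/H$. The operator $D$ intertwines the actions of $G$, and of $U(\mathfrak g)$, on the two line bundles. Take $r$ small enough that $n$ of the vector fields coming from $\mathfrak g$ form a frame near $\overline B$.

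Let $f$ be a distribution. On $B$ it is a finite sum of derivatives of $L^2$ functions. Expressing these derivatives by means of the frame, we get a finite sum $f=\sum_i w_i\cdot f_i$ in $B$, with $w_i\in U(\mathfrak g)$ and $f_i\in L^2(B)$. Then $v=\sum_iw_i\cdot\mathcal Ef_i$ solves $Dv=f$ in $B$.

Finally let $f$ be smooth. We use the theorem of Dixmier and Malliavin [DM, Théorème 3.3]: if $\pi$ is a continuous representation of $G$ on a Fréchet space and $\mathcal U$ is a neighbourhood of $1$, every smooth vector is a finite sum $\sum_i\pi(\eta_i)f_i$, with $\eta_i\in C_c^\infty(\mathcal U)$ and the $f_i$ smooth vectors.

Take $U=B_{r/2}$, and $\mathcal U$ such that $\mathcal U^{-1}U\subset B$. Apply the theorem to $f$ in the space of smooth sections. Let $v_i=\mathcal E(f_i|_B)$, extended by zero, and put $v=\sum_i\pi(\eta_i)v_i$. This section is smooth because $G$ acts transitively. In $U$ we have
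$$Dv=\sum_i\pi(\eta_i)Dv_i=\sum_i\pi(\eta_i)f_i=f .$$
The theorem stated in the introduction is proved. $\Box$
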